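\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An Optimal Deterministic Rescaling for Convex Bodies\\ in the Oracle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By John's theorem, every convex body in $\R^n$ has an affine image that lies between two concentric balls whose radii differ by a factor of $n$. For a body given by a separation oracle, the shallow-cut ellipsoid method finds such a \emph{rounding} with a factor of about $n^{3/2}$. Since the 1980s this exponent has been improved only with the help of randomness. We give a deterministic polynomial time algorithm that achieves the factor $n+\eps$. This is optimal, because a simplex admits no factor below $n$. The algorithm runs the \emph{perceptron} on an extended formulation of the Euclidean ball and turns every unsuccessful run into a \emph{multi-rank rescaling}. The same method rounds a body with respect to any polytope that has a compact extended formulation.
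\end{abstract}

\section{Introduction}

A basic task in algorithmic convexity is to bring a convex body $K\subseteq\R^n$ into a good position. Let $B$ be the Euclidean unit ball. An invertible affine map $F$ is a \emph{$\lambda$-rounding} of $K$ if
\[
 \tfrac1\lambda B\subseteq F(K)\subseteq B .
\]
John~\cite{John} proved that an $n$-rounding always exists, and for a simplex nothing better is possible. Rounding is the first step of Lenstra's algorithm for integer programming~\cite{Lenstra} and of algorithms for volume computation~\cite{DFK,KLS}.

If $K$ is a polytope with an explicit list of facets or vertices, John's bound can be approached in deterministic polynomial time~\cite{KT,Khachiyan}. Many bodies, such as spectrahedra, projections of polytopes and polytopes from combinatorial optimization, come with no such list. The standard way to treat them is through a \emph{separation oracle}, which on input $x$ either confirms that $x\in K$ or returns a hyperplane separating $x$ from $K$. In this model the classical theorem of Gr\"otschel, Lov\'asz and Schrijver gives a $(n+1)\sqrt n$-rounding \cite[Theorem~4.6.1]{GLS}; see also~\cite{Lovasz}. A construction of Kochol~\cite{Kochol} saves a factor of order $\sqrt{\log n}$. To our knowledge no better deterministic bound is known. Randomized algorithms reach $(1+o(1))n$ by estimating the covariance matrix of $K$ from samples~\cite{KLS}. For centrally symmetric bodies the deterministic factor is $O(n)$ \cite[Theorem~4.6.3]{GLS}, and it was recently shown that this is optimal up to a logarithm for the associated containment problem~\cite{ERRS}.

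The loss of $\sqrt n$ has a simple cause. Suppose that $K\subseteq B$. A single valid inequality lets us shrink the enclosing ellipsoid only if it passes within distance $1/n$ of the center. The shallow-cut method therefore queries points at about this distance, and stops when all of them lie in $K$. But the convex hull of polynomially many points of norm $1/n$ has inradius $O(n^{-3/2}\sqrt{\log n})$~\cite{BF}. A better algorithm has to query points much farther out, where no single answer of the oracle is of any use.

A way to combine many inequalities comes from \emph{rescaling algorithms} for linear programming. Dunagan and Vempala~\cite{DV} made the perceptron polynomial by a randomized rescaling, and Pe\~na and Soheili~\cite{PS} gave a deterministic one. Hoberg and Rothvoss~\cite{HR}, and independently Dadush, V\'egh and Zambelli~\cite{DVZ}, introduced a \emph{multi-rank} rescaling. It merges the constraints found in one phase into a single quadratic inequality. Hoberg and Rothvoss also showed that their algorithm ends with an $\tilde O(n)$-well rounded position of the feasible cone. That argument needs a margin in every one of the listed constraints, which an oracle does not certify.

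\subsection{Our contribution}

Algorithm~\ref{alg:main} shows the form of our method. It keeps the two phases of a rescaled perceptron algorithm.

\begin{algorithm}[ht]
\caption{\label{alg:main}}
Start with an affine map $F$ such that $F(K)\subseteq B$. REPEAT:
\begin{enumerate}
\item[(1)] \textbf{Initial phase:} Either find points of $F(K)$ whose convex hull contains $\frac1{n+\eps}B$ and RETURN $F$, or find an inequality $\|Wx+b\|\le 1+\ip ax$ that holds on $F(K)$ and has $\tr W>n$.
\item[(2)] \textbf{Rescaling phase:} Find an affine map $H$ that increases volume and sends $F(K)$ into $B$. Replace $F$ by $H\circ F$.
\end{enumerate}
\end{algorithm}

Our results are the following.
\begin{itemize}
\item[(1)] \emph{Optimal deterministic rounding:} Given a separation oracle for any convex body, we compute an $(n+\eps)$-rounding in deterministic polynomial time (Theorem~\ref{thm:main}). This improves the exponent from $3/2$ to $1$ and matches John's bound up to the additive $\eps$. The result holds in the Turing model with a weak oracle.

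\item[(2)] \emph{Cuts from extended formulations:} A polytope close to the ball has exponentially many vertices, but it can be the projection of a polytope with few facets~\cite{BN}. We try to attach a point of $K$ to each of these facets, in such a way that the slacks write every point of a small ball as a convex combination. This is a conic feasibility problem of polynomial size. If the perceptron fails to solve it, the dual information is exactly the inequality needed in phase~(1).

\item[(3)] \emph{Other model bodies:} The ball can be replaced by any polytope $L$ given by an extended formulation. We find an affine image of $K$ that lies inside $L$ and contains a translate of $-\frac1{n+\eps}L$ (Theorem~\ref{thm:general}). This makes a theorem of Gordon, Litvak, Meyer and Pajor~\cite{GLMP} algorithmic. For general $L$ we know of no earlier polynomial time algorithm, even a randomized one.

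\item[(4)] \emph{Small witnesses for John's theorem:} Every convex body has an inscribed polytope with $O(n\log(2n/\eps))$ vertices and a circumscribed polytope with as many facets that both lie between two homothetic ellipsoids of ratio $n+\eps$ (Corollary~\ref{cor:sandwich}).
\end{itemize}

Throughout, $0<\eps\le1$. We write $\|\cdot\|$ for the Euclidean norm and the operator norm, and $\|\cdot\|_F$ for the Frobenius norm. The determinant of an affine map is that of its linear part. For a point $x$ and a convex body $K$ in $\R^n$ we set $\hat x=(1,x)$ and $\hat K=\{(t,tx):t\ge0,\ x\in K\}$.

\section{Rescaling with a Separation Oracle}

We begin by naming the object that is passed from one phase to the other.

\begin{definition}
Let $K\subseteq B$. A \emph{conic cut} for $K$ consists of a matrix $W\in\R^{n\times n}$, not necessarily symmetric, and vectors $a,b\in\R^n$ such that $\|W\|,\|a\|,\|b\|\le 8n$,
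\[
 \|Wx+b\|\le1+\ip ax\quad\text{for all }x\in K,\qquad\text{and}\qquad \tr W\ge n+\eps/4 .
\]
\end{definition}

The two phases have the following guarantees.

\begin{lemma}\label{lem:initial}
Given a separation oracle for a convex body $K\subseteq B$, one can find in time $\mathrm{poly}(n,1/\eps)$ either points of $K$ whose convex hull contains $\frac1{n+\eps}B$, or a conic cut for $K$.
\end{lemma}

\begin{lemma}\label{lem:rescale}
Given a conic cut for $K\subseteq B$, one can compute an affine map $H$ with $H(K)\subseteq B$ and $\det H\ge\exp(\Omega(\eps^2/n^3))$.
\end{lemma}

Together they give the main result.

\begin{theorem}\label{thm:main}
Let $K\subseteq RB$ be a convex body that contains some ball of radius $\rho$. There is a deterministic algorithm that, given $n,R,\rho,\eps$ and a separation oracle for $K$, computes an affine map $F$ with
\[
 \tfrac1{n+\eps}B\subseteq F(K)\subseteq B .
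\]
Its running time and its number of oracle calls are polynomial in $n$, $1/\eps$ and the encoding lengths of $R$ and $\rho$.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:main} from $F(x)=x/R$, applying the two lemmas to $F(K)$. Since $F(K)\subseteq B$ at all times, the linear part of $F$ has norm at most $1/\rho$. So $\det F$ starts at $R^{-n}$ and never exceeds $\rho^{-n}$. By Lemma~\ref{lem:rescale} there are $O(n^4\eps^{-2}\log(R/\rho))$ rescalings. The phase after the last of them certifies $\frac1{n+\eps}B\subseteq F(K)$.
\end{proof}

We first prove the lemmas with exact arithmetic and an exact oracle. Section~\ref{sec:precision} removes both assumptions.

\subsection{Lifting the Ball}

It is convenient to describe an extended formulation by its slack vectors.

\begin{definition}
A \emph{lift of size $N$} of a polytope $L\subseteq\R^n$ consists of a subspace $V\subseteq\R^N$ and a linear map $\pi=(\pi_0,\bar\pi):\R^N\to\R\times\R^n$ that vanishes on $V^\perp$. With $V_+=V\cap\R^N_{\ge0}$, we require
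\[
 \pi(V_+)=\hat L,\qquad \one\in V,\qquad \pi_0(\one)=1,\qquad \|s\|_\infty\le N\pi_0(s)\ \text{ for all }s\in V_+ .
\]
\end{definition}

The last three conditions are a normalization that can always be arranged.

\begin{lemma}\label{lem:lift}
Let $L$ be the image, under an affine map, of a full-dimensional polytope $\{\zeta:A\zeta\le f\}$ with $N$ inequalities. Then a lift of $L$ of size at most $N$ can be computed by solving $N$ linear programs. If $L\subseteq B$, every lift of $L$ satisfies $\|\pi_0\|\le1$ and $\|\bar\pi\|\le1$.
\end{lemma}

\begin{proof}
Discard zero rows of $A$. For each inequality find a point of the polytope that maximizes its slack, and let $\zeta^0$ be the average of these points. Scale the inequalities so that $f-A\zeta^0=\one$. Then every slack is at most $N$ on the polytope.

Let $V=\{tf-A\zeta\}$, where $t$ and $\zeta$ are arbitrary. Suppose that $tf-A\zeta\ge0$ and $t\le0$. Then $A(\zeta-t\zeta^0)\le t\one\le0$. Boundedness forces $\zeta=t\zeta^0$, and hence $t=0$ and $\zeta=0$. This shows that $(t,\zeta)\mapsto tf-A\zeta$ is injective, and that every nonzero element of $V_+$ has $t>0$ and $\zeta/t$ in the polytope. If the affine map is $\zeta\mapsto\Phi\zeta+\phi$, then $\pi(tf-A\zeta)=(t,\Phi\zeta+t\phi)$ defines a lift.

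For the norms it suffices to consider $s\in V$ with $\|s\|\le1$. Then $\one\pm s\in V_+$, and $L\subseteq B$ gives $\|\bar\pi\one\pm\bar\pi s\|\le1\pm\pi_0s$. Both right-hand sides are nonnegative, so $|\pi_0s|\le1$. Adding the two inequalities gives $\|\bar\pi s\|\le1$.
\end{proof}

The next lemma is a simple rational version of a construction of Ben-Tal and Nemirovski~\cite{BN}. It computes the Euclidean norm one coordinate at a time, replacing each circle by a polygon.

\begin{lemma}\label{lem:ball}
For rational $0<\delta\le1$ one can compute a polytope $L$ with $\frac1{1+\delta}B\subseteq L\subseteq B$ together with a rational lift of size $O(n^{3/2}\delta^{-1/2})$.
\end{lemma}

\begin{proof}
Let $q=\lceil\sqrt{2n/\delta}\,\rceil$, and let $D$ consist of the unit vectors $\pm(q^2-i^2,\,2qi)/(q^2+i^2)$ for integers $|i|\le q$. Consecutive vectors of $D$ form an angle of at most $2/q$. Hence, for all $w\in\R^2$,
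\[
 \|w\|\ge\max_{d\in D}\ip dw\ge\cos(1/q)\|w\|\ge e^{-1/q^2}\|w\| .
\]
Fix the constants $t_0=0$ and $t_n=\frac1{1+\delta}$. In the variables $y\in\R^n$ and $t_1,\dots,t_{n-1}$, consider the system
\[
 d_1t_{j-1}+d_2y_j\le t_j\qquad(d\in D,\ 1\le j\le n),
\]
and let $L$ be its projection onto $y$. If $\|y\|\le t_n$, then choosing $t_j=\|(y_1,\dots,y_j)\|$ for $j<n$ gives a solution. Conversely, every solution has $\|(t_{j-1},y_j)\|\le e^{1/q^2}t_j$. By induction $\|(y_1,\dots,y_j)\|\le e^{j/q^2}t_j$, so $\|y\|\le e^{\delta/2}t_n\le1$. The solution set is bounded, and the point $y=0$, $t_j=jt_n/n$ is strictly feasible. Now apply Lemma~\ref{lem:lift}.
\end{proof}

\subsection{The Perceptron on the Lifted Cone}

Fix a polytope $L\subseteq B$ with a lift $(V,\pi)$ of size $N$, and a radius $0<r\le1/n$. Let $\mathcal U$ be the linear space of all matrices $X\in\R^{(n+1)\times N}$ for which there are $\tau\in\R$ and $c'\in\R^n$ with
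\begin{equation}\label{eq:U}
 Xs=\big(\tau\,\pi_0(s),\ \ \pi_0(s)\,c'-\tau r\,\bar\pi(s)\big)\qquad\text{for all }s\in V .
\end{equation}
We call this the \emph{free} variant. In the \emph{centered} variant we also require $c'=0$. In both variants, \eqref{eq:U} says nothing about the action of $X$ on $V^\perp$. We write $\Pi_{\mathcal U}$ and $\Pi_V$ for the orthogonal projections onto $\mathcal U$ and $V$.

We look for $X\in\mathcal U$ with all columns in $\hat K$. Such a matrix maps $V_+$ into $\hat K$, and so places a copy of $-rL$ inside $K$. Algorithm~\ref{alg:perceptron} is the perceptron for this problem. It has two further parameters $0<\theta,\eta\le\frac12$.

\begin{algorithm}[ht]
\caption{\label{alg:perceptron}}
Set $\Delta=\eta/(6N^2)$, $T=\lceil4/(\theta\Delta)^2\rceil$ and $X=0$. FOR $i=1$ TO $T$ DO:
\begin{enumerate}
\item[(1)] Write the $k$-th column of $X$ as $(w_k,p_k)\in\R\times\R^n$. For every $k$ with $w_k>0$, query $x_k=p_k/w_k$.
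\item[(2)] IF all $w_k>0$ and all $x_k\in K$, THEN RETURN $x_1,\dots,x_N$. Otherwise let $k=k_i$ be a column that fails.
\item[(3)] IF $w_k\le0$, set $y_i=(1,0)$. Otherwise the oracle gives a unit vector $g$ such that $\ip gx\le\beta$ on $K$, where $\beta=\ip g{x_k}$. IF $\beta<\theta$, RETURN $g$. Otherwise set $y_i=(1,-g/\beta)$.
\item[(4)] Update $X:=X+\Pi_{\mathcal U}(y_ie_k^T)$.
\end{enumerate}
RETURN $Y=\frac1T\sum_{i=1}^Ty_ie_{k_i}^T$.
\end{algorithm}

\begin{lemma}\label{lem:perceptron}
Let $K\subseteq2B$ be a convex body. Algorithm~\ref{alg:perceptron} makes $O(N^5\theta^{-2}\eta^{-2})$ oracle calls, and its output yields one of the following.
\begin{enumerate}
\item[(a)] A vector $c$ and $N$ points of $K$ whose convex hull contains $c-rL$. In the centered variant $c=0$.
\item[(b)] A vector $u$ with $\frac34\le\|u\|\le1$ and $\ip ux\le2\theta$ for all $x\in K$.
\item[(c)] A triple $(W,a,b)$ with $\|W\|,\|a\|\le1/\theta$ and $\|b\|\le1$ such that
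\[
 (1+\ip ax,\ Wx+b)\in\hat L\quad\text{for all }x\in K,\qquad\text{and}\qquad r\tr W\ge1-\eta .
\]
In the free variant we also have $\|a\|\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $NT$ calls. Suppose that the algorithm stops in step~(2). Taking $s=\one$ in \eqref{eq:U} gives $\tau=\sum_kw_k>0$. Given $z\in L$, choose $s\in V_+$ with $\pi s=(1,z)$. Then \eqref{eq:U} reads
\[
 \sum_ks_kw_k=\tau,\qquad\sum_ks_kw_kx_k=c'-\tau rz .
\]
This is outcome (a) with $c=c'/\tau$. If the algorithm stops in step~(3), then any $u\in B$ with $\|u-g\|\le\theta/2$ gives outcome~(b).

Now suppose that all $T$ iterations are completed. We use only the following properties of $y_i=(1,\bar y_i)$, where $X$ is the matrix at the start of iteration $i$:
\begin{equation}\label{eq:cuts}
 \|\bar y_i\|\le1/\theta,\qquad\ip{y_i}{\hat x}\ge-\Delta\ \text{ for all }x\in K,\qquad\ip{y_i}{Xe_{k_i}}\le1 .
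\end{equation}
The last two even hold with right-hand side $0$; the slack is reserved for rounding errors.

By \eqref{eq:cuts}, each update increases $\|X\|_F^2$ by at most $2+1+\theta^{-2}\le4\theta^{-2}$. At the end $\Pi_{\mathcal U}Y=X/T$ has Frobenius norm at most $2/(\theta\sqrt T)\le\Delta$. Therefore
\begin{equation}\label{eq:dual}
 |\tr(X'Y^T)|\le\Delta\|X'\|_F\qquad\text{for all }X'\in\mathcal U .
\end{equation}

We first turn $Y$ into an affine map from $K$ to $V_+$. The matrix $X'=Y(I-\Pi_V)$ vanishes on $V$, so it lies in $\mathcal U$. For this choice \eqref{eq:dual} gives $\|Y(I-\Pi_V)\|_F\le\Delta$. Define
\begin{equation}\label{eq:s}
 s(x)=\Pi_VY^T\hat x+4\Delta\one\ \in V .
\end{equation}
For $x\in2B$ we have $\|\hat x\|\le3$, and so $s(x)\ge Y^T\hat x+\Delta\one$ in every coordinate. By \eqref{eq:cuts}, $Y^T\hat x\ge-\Delta\one$ both for $x\in K$ and for $x\in\theta B$. Hence
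\[
 s(x)\in V_+\qquad\text{for all }x\in K\cup\theta B .
\]
Every $y_i$ has first coordinate $1$, so $Y^T\hat0$ is a probability vector. It follows that $\|s(0)\|_\infty\ge1/N$, and by the definition of a lift
\[
 \gamma:=\pi_0(s(0))\ge1/N^2 .
\]
We can therefore define $W,a,b$ by $\pi s(x)=\gamma\cdot(1+\ip ax,\ Wx+b)$. For $x\in K\cup\theta B$ this vector lies in $\hat L$, and in particular $\|Wx+b\|\le1+\ip ax$. Using this at $0$ and at $\pm x$ with $\|x\|=\theta$ gives $\|b\|\le1$, $\|a\|\le1/\theta$ and $\|W\|\le1/\theta$.

It remains to bound the trace. By \eqref{eq:s}, the $(n+1)\times(n+1)$ matrix $\pi Y^T$ has the form
\[
 \pi Y^T=\begin{pmatrix}\gamma-4\Delta&\gamma a^T\\ *&\gamma W\end{pmatrix}.
\]
The matrix $X'=\operatorname{diag}(1,-rI)\,\pi$ lies in $\mathcal U$, and Lemma~\ref{lem:lift} gives $\|X'\|_F^2\le1+r^2n\le2$. So \eqref{eq:dual} yields $\gamma-4\Delta-r\gamma\tr W\le2\Delta$. Thus
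\[
 r\tr W\ge1-6\Delta/\gamma\ge1-\eta .
\]
In the free variant, the matrix $X':s\mapsto(0,\pi_0(s)c')$ lies in $\mathcal U$ for every unit vector $c'$, and it has $\|X'\|_F\le1$. For this choice \eqref{eq:dual} reads $\gamma|\ip a{c'}|\le\Delta$. Hence $\|a\|\le\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:initial}]
Take $L$ from Lemma~\ref{lem:ball} and run the centered variant with
\[
 \delta=\eta=\frac{\eps}{20n},\qquad r=\frac1{n+\eps/2},\qquad\theta=\frac1{8n}.
\]
In case (a) the convex hull contains $\frac r{1+\delta}B$, and $(n+\eps/2)(1+\delta)\le n+3\eps/4$.

In case (c) the triple is a conic cut, because $L\subseteq B$ and $\tr W\ge(n+\eps/2)(1-\eta)\ge n+\eps/4$.

In case (b) set $W=4n\,uu^T$, $a=-4n\,u$ and $b=-u$. On $K$ we have $1+\ip ax\ge0$ and $Wx+b=-(1+\ip ax)u$. Also $\tr W\ge9n/4\ge n+1$. So this is a conic cut as well.
\end{proof}

\subsection{Multi-rank Rescaling}

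As in the usual proof of John's theorem, the first-order change in volume is governed by a trace.

\begin{lemma}\label{lem:det}
Suppose that $\|W\|\le\Gamma$ with $\Gamma\ge1$, and that $\tr W\ge n+\eps/4$. Let
\[
 \alpha=\frac{\eps}{16n\Gamma^2},\qquad\mu=1+\alpha+\alpha^2\Gamma^2 .
\]
Then $\det\big((I+\alpha W)/\mu\big)\ge\exp\big(\eps^2/(128n\Gamma^2)\big)$.
\end{lemma}

\begin{proof}
Every complex eigenvalue $\lambda$ of $\alpha W$ has $|\lambda|\le\alpha\Gamma\le\frac12$, and so $\ln|1+\lambda|\ge\operatorname{Re}\lambda-\alpha^2\Gamma^2$. The determinant is positive, and its logarithm is at least
\[
 \alpha\tr W-n\alpha^2\Gamma^2-n(\alpha+\alpha^2\Gamma^2)\ \ge\ \frac{\alpha\eps}4-2n\alpha^2\Gamma^2\ =\ \frac{\alpha\eps}8 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rescale}]
Let $G(x)=Wx+b-a$ and $\Gamma=24n$. For $x\in K\subseteq B$ we have $\|G(x)\|\le\Gamma$ and
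\[
 \ip x{G(x)}\le\|Wx+b\|-\ip ax\le1 .
\]
With $\alpha$ and $\mu$ from Lemma~\ref{lem:det}, this gives $\|x+\alpha G(x)\|^2\le1+2\alpha+\alpha^2\Gamma^2\le\mu^2$. So $H(x)=(x+\alpha G(x))/\mu$ maps $K$ into $B$, and Lemma~\ref{lem:det} bounds its determinant.
\end{proof}

\subsection{Finite Precision and Weak Oracles}\label{sec:precision}

We now complete the proof of Theorem~\ref{thm:main} in the Turing model, with rational $\eps$. A \emph{weak} separation oracle receives a rational point $x$ and a tolerance $\nu>0$. It either asserts that $x\in K+\nu B$, or returns a rational $g\ne0$ with $\ip g{x'-x}\le\nu\|g\|$ for all $x'\in K$. When $R$ and $\rho$ are known, this is polynomially equivalent to the definition in~\cite{GLS}. If $J$ is the linear part of $F$, then a call for $K$ with tolerance at most $\nu/\|J\|$ answers a call for $F(K)$ with tolerance $\nu$.

Let $\nu$ be the reciprocal of a sufficiently large integer that is polynomial in $n,N,1/\theta,1/\eta$ and $1/\eps$. We change step~(3) of Algorithm~\ref{alg:perceptron} as follows.
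\begin{itemize}
\item For the normalized vector $g$ we use $\beta=\ip g{x_k}+\nu$. Then $\ip gx\le\beta$ is still valid on $K$. The test $\beta<\theta$ is decided exactly by squaring.
\item We replace $-g/\beta$ by a vector of $\nu\mathbb Z^n$ that is no longer and lies within distance $2\nu\sqrt n$. In case (b) we choose $u$ from the same grid.
\end{itemize}
The first property in \eqref{eq:cuts} is preserved. For $x\in K$ we get $\ip{y_i}{\hat x}\ge-4\nu\sqrt n\ge-\Delta$. By induction $\|X\|_F\le2\sqrt T/\theta$, and so $\ip{y_i}{Xe_k}\le\|X\|_F(\nu/\theta+2\nu\sqrt n)\le1$. Thus \eqref{eq:cuts} holds, and outcomes (b) and (c) remain exactly valid.

In outcome (a) we only learn that $c-rL\subseteq K+\nu B$. Every model body that we use contains $\frac1{2n}B$, so $\nu B\subseteq-2n\nu L$. Comparing support functions gives $c-(r-2n\nu)L\subseteq K$. For small $\nu$ this loss is absorbed by the gap between $n+3\eps/4$ and $n+\eps$.

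Finally, $\pi$, $\Pi_V$ and $\Pi_{\mathcal U}$ are fixed rational matrices, and all $y_i$ lie on a fixed grid. So $X$, $Y$ and $H$ have polynomial encoding length, with a bound that does not depend on $F$. If the entries of $F$ are kept over a common denominator, each rescaling adds polynomially many bits to them. The whole algorithm therefore runs in polynomial time.

By the reductions in~\cite{GLS}, Theorem~\ref{thm:main} also holds for a weak optimization oracle, and for a weak membership oracle if the center of the inner ball is known.

\section{Rescaling for Other Model Bodies}

Gordon, Litvak, Meyer and Pajor~\cite{GLMP} extended John's theorem to any two convex bodies $K,L\subseteq\R^n$: some affine image of $K$ lies in $L$ and contains a translate of $-\frac1nL$. The free variant of Algorithm~\ref{alg:perceptron} gives an algorithm for this.

\begin{theorem}\label{thm:general}
Let $K$ be as in Theorem~\ref{thm:main}. Let $L\subseteq\R^n$ be a full-dimensional polytope, given as an affine image of a full-dimensional rational polytope $\{\zeta:A\zeta\le f\}$. There is a deterministic algorithm that computes an affine map $F$ and a vector $c$ with
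\[
 c-\tfrac1{n+\eps}L\ \subseteq\ F(K)\ \subseteq\ L .
\]
It runs in time polynomial in $1/\eps$ and the length of the input.
\end{theorem}

The model body may have exponentially many vertices and facets, as zonotopes, permutahedra and spanning tree polytopes do. The factor $n$ is again optimal, since a simplex $L$ contains no translate of $-\lambda L$ with $\lambda>1/n$.

\begin{proof}
The claim is invariant under affine changes of $K$ and of $L$, and linear programming provides a separation oracle for $L$. By Theorem~\ref{thm:main} we may therefore assume
\[
 B\subseteq K\subseteq2nB,\qquad\tfrac1{2n}B\subseteq L\subseteq B .
\]
Compute a lift of $L$ by Lemma~\ref{lem:lift}, and set
\[
 r=\frac1{n+\eps/2},\qquad\eta=\frac\eps{20n},\qquad\theta=\frac1{32n^3}.
\]
We maintain a map $F(x)=Jx+v$ with $F(K)\subseteq L$, starting from $F(x)=x/(4n^3)$. Since $B\subseteq K$, we have $v\in B$, $\|J\|\le1$ and $JK\subseteq2B$. Each phase runs the free variant of Algorithm~\ref{alg:perceptron} on the body $JK$.

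In case (a) we have $c+v-rL\subseteq F(K)$, and we stop. In the other two cases we construct an affine map $G$ with $G(JK)\subseteq L$ whose linear part $W'$ satisfies $\|W'\|\le1/\theta$ and $\tr W'\ge n+\eps/4$.
\begin{itemize}
\item In case (b), the inclusion $B\subseteq K$ gives $\|J^Tu\|\le2\theta$. Hence $|\ip ux|\le4n\theta=1/(8n^2)$ on $JK$. The map $G(x)=4n\ip ux\,u$ sends $JK$ into $\frac1{2n}B\subseteq L$, and its trace is at least $9n/4$.
\item In case (c), we have $0\le1+\ip ax\le1+2\eta$ on $JK$. Since $0\in L$, the map $G(x)=(Wx+b)/(1+2\eta)$ sends $JK$ into $L$. Its trace is at least $(n+\eps/2)(1-3\eta)\ge n+\eps/4$.
\end{itemize}
Take $\alpha$ and $\mu$ from Lemma~\ref{lem:det} with $\Gamma=1/\theta$, and update
\[
 F:=(F+\alpha\,G\circ J)/\mu .
\]
This is a convex combination of $F$, $G\circ J$ and the zero map, so it still sends $K$ into $L$. Its linear part is $(I+\alpha W')J/\mu$. Thus $\det F$ grows by a factor of $\exp(\Omega(\eps^2/n^7))$ in each phase. It starts at $(4n^3)^{-n}$ and never exceeds $1$, so the number of phases is polynomial. Section~\ref{sec:precision} applies without change.
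\end{proof}

\section{Sandwiching by Small Polytopes}

Run with exact arithmetic, the algorithm of the previous section also proves a geometric statement. It is known that the contact points in John's theorem can be sparsified~\cite{Rudelson,Srivastava}, which yields a small polytope on one side of the body. Here we obtain small polytopes on both sides, for the same shape of ellipsoid.

\begin{corollary}\label{cor:sandwich}
For every convex body $K\subseteq\R^n$ there are an ellipsoid $E$ centered at the origin, vectors $c,c'$, and polytopes $Q,P$ with
\[
 c+E\ \subseteq\ Q\ \subseteq\ K\ \subseteq\ P\ \subseteq\ c'+(n+\eps)E ,
\]
where $Q$ has $O(n\log(2n/\eps))$ vertices and $P$ has $O(n\log(2n/\eps))$ facets.
\end{corollary}

\begin{proof}
Let $\delta=\eps/(20n)$. Ben-Tal and Nemirovski~\cite{BN} construct a polytope $L$ with $\frac1{1+\delta}B\subseteq L\subseteq B$ that is a projection of a polyhedron with $O(n\log(2/\delta))$ inequalities. Factor out the lineality space of this polyhedron, bound the sum of its slacks by a large constant, and pass to its affine hull. Then Lemma~\ref{lem:lift} gives a lift of $L$ of size $N=O(n\log(2n/\eps))$. Run the algorithm from the proof of Theorem~\ref{thm:general} with this lift. The $N$ points found in the last phase span a polytope $Q\subseteq K$ such that $F(Q)$ contains a ball of radius $\frac r{1+\delta}\ge\frac1{n+\eps}$.

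To obtain $P$, call an affine map \emph{certified} if it equals $\bar\pi\circ\sigma$ for an affine map $\sigma:\R^n\to V$ with $\pi_0\circ\sigma\equiv1$ and $\sigma\ge0$ on $K$. Convex combinations of certified maps are certified. An affine map that sends $K$ into a segment of $L$ is certified, as one sees by lifting the two endpoints to $V_+$. This covers the zero map and the map $G\circ J$ in case (b). It also covers the initial map, which is the average of the $n$ maps $x\mapsto x_je_j/(4n^2)$. In case (c), choose $s^0\in V_+$ with $\pi s^0=(1,0)$. With $s(\cdot)$ from \eqref{eq:s}, the map $G\circ J$ is certified by
\[
 \sigma(x)=\frac{s(Jx)/\gamma+(2\eta-\ip a{Jx})\,s^0}{1+2\eta}.
\]
Hence the final map $F$ is certified by some $\sigma$. The set $P=\{x:\sigma(x)\ge0\}$ is defined by $N$ inequalities, contains $K$, and satisfies $F(P)\subseteq L\subseteq B$.
\end{proof}

\paragraph{Running time.}
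We have not optimized the polynomials, and they are large. As analyzed, the algorithm of Theorem~\ref{thm:main} makes $O(n^{18}\eps^{-13/2}\log(2R/\rho))$ oracle calls. Our improvement over the shallow-cut method is in the quality of the rounding only. We leave open whether the dependence on $1/\eps$ can be made logarithmic.

\paragraph{Related ideas.}
The two-phase structure and the multi-rank update come from~\cite{HR,DVZ}, and the bound on $\|X\|_F$ is the classical perceptron argument~\cite{Novikoff}. Multiplying one system of inequalities with a cone given by an oracle is the idea behind the lifts of Lov\'asz and Schrijver~\cite{LS}. Linear certificates similar to \eqref{eq:U} are used as sufficient conditions for containment in robust optimization and control, for bodies given explicitly~\cite{ZH,ST}. What we add is that, for a lift of the ball and an arbitrary body, the failure of such a certificate always permits a rescaling, down to John's threshold $1/n$.

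\end{document}
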